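\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\mse}{mse}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\def\R{\mathbb{R}}
\def\eps{\epsilon}

\begin{document}

\title{Compressed Sensing Reduces to Denoising}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give efficient algorithms for compressed sensing with an arbitrary signal model. The task is to estimate $x\in\R^n$ from $m$ linear measurements when its structure is known only through a \emph{denoiser}: a black box $D$ with
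\[
\E\norm{D(x+\sigma Z,\sigma)-x}^2\le d\sigma^2,\qquad Z\sim N(0,I_n),
\]
at all noise levels $\sigma$ of interest. Donoho, Johnstone and Montanari, and Metzler, Maleki and Baraniuk, predicted that about $d$ Gaussian measurements then allow efficient recovery. This was known for proximal maps of convex functions, and asymptotically for Lipschitz denoisers. Our results are:
\begin{itemize}
\item The prediction holds for \emph{every} denoiser. For each fixed $\eps>0$, a polynomial-time algorithm stably recovers $x$ from $(1+\eps)d$ nonadaptive measurements, plus a lower-order term independent of $n$.
\item Given the posterior mean denoiser of any prior, as in a diffusion model, $(2+\eps)H$ measurements suffice, where $e^{-H}$ is the prior mass near $x$. No black-box scheme with subexponentially many calls improves the constant $2$, even with adaptive measurements.
\item For every set of signals, the best denoiser yields the optimal number of nonadaptive measurements up to a constant factor. With $R$ rounds of adaptivity one needs $(1+m/R)^R=\Omega(d)$. This extends the lower bound of Price and Woodruff from sparse vectors to all models.
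\end{itemize}
\end{abstract}

\section{Introduction}

\emph{Compressed sensing} recovers a structured vector from few linear measurements. The structure is described by a \emph{model} $T\subseteq\R^n$, and the standard \emph{$\ell_2/\ell_2$ guarantee} asks that for every $x\in\R^n$, with probability at least $2/3$,
\begin{equation}\label{eq:l2l2}
\norm{\hat x-x}\le C\cdot\dist(x,T).
\end{equation}
When $T$ is the set of $k$-sparse vectors, $\Theta(k\log(n/k))$ nonadaptive measurements are necessary and sufficient, and recovery is efficient~\cite{CRT06,GLPS10,PW11}. Adaptive measurements reduce this to $O(k\log\log(n/k))$~\cite{IPW11}, and Price and Woodruff~\cite{PW13} proved that $\Omega(\log\log n)$ are needed. These lower bounds treat each measurement as one use of a Gaussian channel.

Many of the best models for real signals come with no explicit set $T$. They are available only as programs that remove Gaussian noise. A diffusion model, for example, is a network trained for this one task. For such a denoiser $D$ and a signal $x$, write
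\[
\mse(\sigma)=\E\norm{D(x+\sigma Z,\sigma)-x}^2 .
\]
Suppose we observe $b=Ax+\nu\xi$, where $A\in\R^{m\times n}$ and $\xi\in\R^m$ have independent $N(0,1)$ entries. There is a well-known prediction for what can be done efficiently~\cite{DJM13,MMB16}. It says that approximate message passing (AMP) behaves as if it were denoising $x$ at a sequence of noise levels given by the \emph{state evolution} $\sigma_{t+1}^2=(\mse(\sigma_t)+\nu^2)/m$. The largest fixed point is described by
\begin{equation}\label{eq:E}
E_d=\sup\{d\sigma^2 : \mse(\sigma)+\nu^2>d\sigma^2\}\qquad(\sup\emptyset=0),
\end{equation}
and the predicted value of $\norm{\hat x-x}^2+\nu^2$ is $E_m$. In particular, without noise, recovery should be exact once $m$ exceeds $\sup_\sigma\mse(\sigma)/\sigma^2$.

Existing proofs need $D$ to be regular, because the vectors that an iterative algorithm passes to $D$ only resemble $x+\sigma Z$. Trained networks come with no such regularity, and even the optimal denoiser of a multimodal prior can have a very large Lipschitz constant. This leaves two questions. Is the ability to denoise enough, by itself, for efficient compressed sensing? And could other measurements, possibly adaptive ones, do better?

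\paragraph{Our results.}
We answer the first question affirmatively, with the predicted constant. Normalize so that $\norm{x}^2+\nu^2\le1$. Theorem~\ref{thm:main} gives an algorithm that uses
\[
m=(1+\eps)d+\poly(1/\eps)\log^2(B/\delta)
\]
measurements and, for every denoiser and every signal, achieves
\[
\norm{\hat x-x}^2+\nu^2\le(1+\eps)E_d+2^{-B}
\]
with probability $1-\delta$. It runs in polynomial time for each fixed $\eps$. Nothing is assumed about $D$. It may be discontinuous, and it may be useless on every signal other than $x$. If we give up constant factors, then $\poly(B/\delta)$ calls to $D$ suffice (Theorem~\ref{thm:fast}). The leading term $d$ is optimal, as projection onto a $d$-dimensional subspace shows.

Now let $D$ be the posterior mean for an arbitrary bounded prior $\mu$, and suppose $\mu$ gives mass $e^{-H}$ to the ball of radius $r$ around $x$. For $d>2H$ we obtain squared error at most about $(r^2+\nu^2)/(1-2H/d)$ (Corollary~\ref{cor:prior}). Stable recovery therefore begins at $2H$ measurements. For $k$-sparse sign vectors with $k=o(n)$ this is $2k\log(n/k)$, the threshold of $\ell_1$ minimization~\cite{DT09}. A learned denoiser that is accurate only on average still gives $O(H)$ measurements (Corollary~\ref{cor:learned}).

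For the second question we prove two lower bounds. If the prior is accessible only through its denoiser, then $2H$ is optimal even for adaptive measurements (Theorem~\ref{thm:blackbox}). If the scheme may be designed for the model $T$, with unlimited computation, then our reduction applied to the best denoiser is still optimal among nonadaptive schemes, up to a constant factor and the additive term. Moreover, for every $T$, adaptivity can reduce $d$ to no less than $\log d-O(1)$ (Theorem~\ref{thm:models}). For $1$-sparse vectors this is the bound of~\cite{PW13}, and it is attained~\cite{IPW11}.

Our algorithms need Gaussian measurements, and their guarantee holds for each fixed signal. They are not AMP, and we make no claim about how AMP behaves with an irregular denoiser.

\paragraph{Related work.}
The link between denoising risk and the number of measurements was put forward in~\cite{DJM13}. It was extended to general denoisers in~\cite{MMB16}, with state evolution as an empirical finding. State evolution is a theorem for separable Lipschitz denoisers~\cite{BM11,RV18}. The closest result to ours is that of Berthier, Montanari and Nguyen~\cite{BMN20}, who prove it for uniformly Lipschitz denoisers and a fixed number of iterations, as $n\to\infty$ with $m/n$ tending to a positive constant. For proximal maps of convex functions the prediction follows from~\cite{ALMT14,OH16}. Model-based algorithms~\cite{BCDH10,HIS15} instead assume exact or approximate projections onto $T$ that work on all inputs.

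Compressed sensing with generative models was introduced in~\cite{BJPD17}. Jalal, Karmalkar, Dimakis and Price~\cite{JKDP21} showed that posterior sampling succeeds with $O(H)$ Gaussian measurements, where $e^H$ is an approximate covering number of the prior, and that this is nearly optimal for every prior. However, posterior sampling from a diffusion model is cryptographically hard for worst-case measurement matrices~\cite{GJPPX24}, and efficient samplers use conditions such as local log-concavity~\cite{XGP25}. To our knowledge, Corollary~\ref{cor:learned} is the first to reach the bound of~\cite{JKDP21} in polynomial time for arbitrary priors.

If running time is ignored, upper bounds in terms of doubling dimension go back to~\cite{IN07}. Lower bounds for particular generative models appear in~\cite{KKP20}. Further bounds for adaptive sparse recovery appear in~\cite{NSWZ18,KP19}.

\paragraph{Our techniques.}
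We reverse the viewpoint of~\cite{PW11,PW13} and use measurements to \emph{simulate} a Gaussian channel. Given any point $p$, we turn $O(\norm{x-p}^2/\sigma^2+\log(1/\eta))$ measurements into a sample whose law is within $\eta$ of $N(x,\sigma^2I)$ in total variation. No denoiser can tell the difference. Channel simulation has been used for compression with diffusion models~\cite{TSHM22}, including a heuristic that selects noise vectors by their inner products with the residual~\cite{OMME25}. Our sampler instead uses the fact that a noncentral chi-squared law is a Poisson mixture of central ones.

Simulating and then denoising halves the error at a cost of $O(d)$ measurements. Taking new measurements for every halving would cost $O(dB)$. The old ones cannot simply be reused, since the current estimate depends on them. But the law of the simulated sample does not depend on $p$. So a cheap simulation at a higher noise level makes the estimate somewhat worse, and also makes it nearly independent of all earlier measurements. We can then run everything again on the same rows, which nearly squares the improvement. The recursion is modeled on the recycling of random bits in~\cite{Nis92,INW94}, and it costs $O(d)$ rows in all.

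For the tight constant it now suffices to gain a large constant factor from $(1+\eps)d$ rows. We do this with a constant number of AMP-like steps, analyzed by the conditioning technique of~\cite{Bol14,BM11}. Each query is a true noisy sample plus a shift of a few standard deviations. Gaussian concentration shows that after a little more noise is added, any denoiser succeeds on such a query with inverse polynomial probability. We enumerate the possibilities and test them on held-out rows.

\section{Notation}

Norms are Euclidean and logarithms are natural. We write $Z$ for a standard Gaussian vector independent of everything else. Two distributions are \emph{$\eta$-close} if their total variation distance is at most $\eta$. A \emph{denoiser} is any measurable map $D:\R^n\times(0,\infty)\to\R^n$, which may use fresh random coins on each call. Running times count real arithmetic operations, elementary functions, random draws and calls to $D$.

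A \emph{row} is a pair $(a_i,b_i)$ with $a_i\sim N(0,I_n)$ and $b_i=\ip{a_i,x}+\nu\xi_i$. Appendix~\ref{app:noise} reduces general $\nu$ to $\nu=0$, so we take $\nu=0$ in the lemmas and in the proofs of Theorems~\ref{thm:fast} and~\ref{thm:main}. For any known $p$, a row then provides the \emph{residual} $\ip{a_i,x-p}$. Chi-squared concentration and a union bound give the following.

\begin{fact}\label{fact:select}
Let $0<\eps\le1$. Given $M$ points and $O(\eps^{-2}\log(2M/\eta))$ rows independent of them, select the point with the least sum of squared residuals. With probability $1-\eta$, its squared distance to $x$ is within a factor $1+\eps$ of the smallest.
\end{fact}

\section{Recovery from $O(d)$ measurements}\label{sec:fast}

In Section~\ref{sec:channel} we simulate a Gaussian channel from Gaussian rows. In Section~\ref{sec:reuse} we combine the simulation with the denoiser and show how to reuse rows.

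\subsection{Simulating a Gaussian channel}\label{sec:channel}

We first turn a Gamma variable of unknown scale into a Poisson variable. We do so by truncating a signed kernel, a method developed for other pairs of distributions in~\cite{LBP24}.

\begin{lemma}\label{lem:poisson}
Let $K\ge2$ be an integer, and let $S$ be a sum of $K$ independent exponential variables with unknown mean $\lambda\le K/64$. From $S$ one can generate, in time $\poly(K)$, an integer $0\le N<K$ that is $3e^{-K}$-close to $\mathrm{Poisson}(\lambda)$.
\end{lemma}

\begin{proof}
Write $(K)_j=K(K+1)\dotsm(K+j-1)$, so that $\E S^j=(K)_j\lambda^j$. Define
\[
q_j(S)=\sum_{i\ge0}\frac{(-1)^iS^{i+j}}{i!\,j!\,(K)_{i+j}}.
\]
Taking expectations term by term gives $\E q_j(S)=e^{-\lambda}\lambda^j/j!$. Grouping terms by $i+j$ gives $\sum_{j\ge0}q_j(S)=1$. Both steps are justified by absolute convergence. In terms of Bessel functions,
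\[
q_j(S)=\frac{S^j}{j!\,(K)_j}\,\phi_{K+j-1}(2\sqrt S),\qquad \phi_a(z)=\Gamma(a+1)(z/2)^{-a}J_a(z).
\]
For $a>0$ we have $|\phi_a(z)|\le1$ for all $z\ge0$, and $\phi_a(z)>0$ for $0\le z\le a$~\cite[\S3.31, \S15.3]{Wat44}. Hence $\sum_j|q_j(S)|\le e^{S/K}$ always, and $q(S)$ is a probability distribution when $S\le K^2/16$.

Draw from $q(S)$ if $S\le K^2/16$, and output $0$ otherwise. The distance of the result from $\mathrm{Poisson}(\lambda)$ is at most
\[
\E\big[e^{S/K}\mathbf 1_{S>K^2/16}\big]\le e^{-31K/16}\,\E e^{32S/K}=e^{-31K/16}(1-32\lambda/K)^{-K}\le e^{-K}.
\]
Capping the output at $K-1$ costs at most $(e\lambda/K)^K\le e^{-K}$ more. Finally, for $S\le K^2/16$ the terms of the series are bounded by $(K/16)^{i+j}/(i!\,j!)$. So $O(K)$ terms determine $q_0,\dotsc,q_{K-1}$ well enough to lose only another $e^{-K}$.
\end{proof}

\begin{lemma}\label{lem:simulate}
Suppose we are given $p\in\R^n$, $\tau>0$, and an integer $K\ge\max(2,\,32\norm{x-p}^2/\tau^2)$. Using $4K$ rows, one can generate a vector that is $3e^{-K}$-close to $N(x,\tau^2I)$.
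\end{lemma}

\begin{proof}
Let $\theta=(x-p)/\tau$ and $s=\norm\theta$. We can compute $r_i=\ip{a_i,\theta}\sim N(0,s^2)$. If these vanish then almost surely $x=p$, and we output $p+\tau Z$.

Otherwise, $S=\frac14\sum_{i\le2K}r_i^2$ is a sum of $K$ independent exponentials with mean $s^2/2\le K/64$. Obtain $N$ from Lemma~\ref{lem:poisson}. Let $A'$ consist of the next $2N+1$ rows, and let $r=A'\theta$. Output
\[
p+\zeta\tau h,\qquad\text{where } h=\frac{(A')^Tr}{\norm r},\quad \zeta\in\{\pm1\},\quad \Pr[\zeta=1\mid r]=\frac1{1+e^{-2\norm r}}.
\]
It suffices to show that $\zeta h\sim N(\theta,I)$ when $N$ is exactly $\mathrm{Poisson}(s^2/2)$.

Given $N$, the parts of the rows of $A'$ orthogonal to $\theta$ are independent of $r$. So the part of $\zeta h$ orthogonal to $\theta$ is standard Gaussian on $\theta^\perp$, independently of $(N,r,\zeta)$. The coordinate of $h$ along $\theta$ is $\chi=\norm r/s$, which given $N$ has the chi distribution with $2N+1$ degrees of freedom. With $\varphi$ the standard normal density, $\chi$ therefore has density
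\[
\sum_{j\ge0}e^{-s^2/2}\frac{(s^2/2)^j}{j!}\cdot\frac{2u^{2j}\varphi(u)}{(2j-1)!!}
=2e^{-s^2/2}\varphi(u)\cosh(su)=\varphi(u-s)+\varphi(u+s)
\]
on $u>0$. Given $\chi=u$, the odds of $\zeta=1$ are $e^{2su}=\varphi(u-s)/\varphi(u+s)$. Thus $\zeta\chi\sim N(s,1)$.
\end{proof}

\subsection{Reusing measurements}\label{sec:reuse}

For the lemmas in the rest of Sections~\ref{sec:fast} and~\ref{sec:sharp}, suppose that we know $d\ge1$ and $\sigma_*>0$ such that
\begin{equation}\label{eq:hyp}
\mse(\sigma)\le d\sigma^2\qquad\text{for all }\sigma\ge\sigma_*.
\end{equation}
We first show that adding noise makes any denoiser robust, provided that a small probability of success is acceptable. The argument resembles randomized smoothing~\cite{CRK19}.

\begin{lemma}\label{lem:robust}
Let $0<\eps\le1$, $u>0$ and $\sigma^2=(1+\eps)\tau^2\ge\sigma_*^2$. Call $D(y+\sqrt\eps\,\tau Z,\sigma)$ a \emph{trial} at $y$, and let $f(y)$ be the probability that its squared distance to $x$ is at most $(1+\eps)^2d\tau^2$. With probability at least $1-(4/\eps)e^{-u^2/4}$ over $Y\sim N(x,\tau^2I)$,
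\[
f(y)\ge(\eps/4)^2e^{-4u^2/\eps}\qquad\text{for every $y$ with }\norm{y-Y}\le u\tau.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:hyp} and Markov's inequality, $\E f(Y)\ge\eps/(1+\eps)\ge\eps/2$. So the closed set $F=\{f\ge\eps/4\}$ contains $Y$ with probability at least $\eps/4$. Gaussian concentration gives
\[
\Pr[Y\in F]\cdot\Pr[\dist(Y,F)>u\tau]\le e^{-u^2/4}.
\]
Hence, with the stated probability, each $y$ in question is within $2u\tau$ of some $y'\in F$. The likelihood ratio of $N(y',\eps\tau^2I)$ to $N(y,\eps\tau^2I)$ has second moment $e^{\norm{y-y'}^2/(\eps\tau^2)}$. By Cauchy--Schwarz, $f(y')^2\le f(y)e^{4u^2/\eps}$.
\end{proof}

\begin{lemma}\label{lem:redraw}
Let $0<\eta<1/2$ and $v'\ge4d\sigma_*^2$. There is a distribution $\mathcal D$ supported on $\{p':\norm{x-p'}^2\le v'\}$, and a procedure $\mathrm{Redraw}(p,v,v')$, such that for every $p$ with $\norm{x-p}^2\le v$ the output is $\eta$-close to $\mathcal D$. The procedure uses $O(dv/v'+\log(1/\eta))$ rows and $\poly(1/\eta)$ calls to $D$.
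\end{lemma}

\begin{proof}
Set $\tau^2=v'/(8d)$. By Lemma~\ref{lem:simulate} we can generate $Y$ that is $\eta/2$-close to $N(x,\tau^2I)$. Make $\poly(1/\eta)$ trials at $Y$ with $\eps=1$. Select one of them by Fact~\ref{fact:select}, with $\eps=1$ and new rows.

If $Y$ is exactly $N(x,\tau^2I)$, the law of the output does not depend on $p$. In that case apply Lemma~\ref{lem:robust} with $u^2=O(\log(1/\eta))$. With probability $1-\eta/2$, some trial has squared error at most $4d\tau^2$ and the selected one has squared error at most $v'$. Let $\mathcal D$ be this law conditioned on squared error at most $v'$.
\end{proof}

We use Redraw in two ways. With $v'<v$ it improves the estimate. With $v'\gg v$ it needs few rows, and its purpose is to forget $p$.

\begin{definition}
A \emph{$G$-refiner with floor $v_*$ and failure probability $\eta$} is a procedure with the following property. For each fixed input $(p,v)$ with $\norm{x-p}^2\le v$ and $v/G\ge v_*$, it outputs $p'$ with $\norm{x-p'}^2\le v/G$, with probability at least $1-\eta$ over its rows and coins.
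\end{definition}

\begin{lemma}\label{lem:recycle}
Let $0<\beta\le1$. Suppose $P_0$ is an $(8/\beta)$-refiner with $k$ rows, floor $v_*\ge2\beta d\sigma_*^2$ and failure probability $\eta<1/2$. Then for every $\ell\ge0$ there is a $G_\ell$-refiner $P_\ell$, where $G_\ell=2^{2^\ell+\ell+2}/\beta$, with floor $v_*$ and failure probability $(2^{\ell+1}-1)\eta$. It uses
\[
k+O(\beta d+\ell\log(1/\eta))
\]
rows, and it calls each of $P_0$ and Redraw at most $2^\ell$ times.
\end{lemma}

\begin{proof}
Let $L_\ell=2^\ell/\beta$, so that $G_\ell=G_{\ell-1}^2/L_\ell$. On input $(p,v)$, set $v_1=v/G_{\ell-1}$ and $v_2=L_\ell v_1$. The procedure $P_\ell$ has three steps.
\begin{enumerate}
\item Compute $p_1=P_{\ell-1}(p,v)$.
\item Compute $p_2=\mathrm{Redraw}(p_1,v_1,v_2)$, using rows that $P_{\ell-1}$ does not use.
\item Output $P_{\ell-1}(p_2,v_2)$, using the \emph{same rows} as in step 1 and new coins.
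\end{enumerate}
Step 2 adds $O(2^{-\ell}\beta d+\log(1/\eta))$ rows. Summing over the levels gives the row count.

Suppose $v/G_\ell\ge v_*$. Both $v/G_{\ell-1}$ and $v_2/G_{\ell-1}=v/G_\ell$ are then at least $v_*$, and $v_2\ge2v_*/\beta\ge4d\sigma_*^2$. So all three calls have legal parameters.

Let $A'$ denote the rows of $P_{\ell-1}$ and $\eta'$ its failure probability. Let $\psi(A',q)$ be the probability, over coins only, that $P_{\ell-1}(q,v_2)$ fails. Condition on $A'$ and on any successful outcome $p_1$ of step 1. Then $p_2$ is $\eta$-close to a distribution $\mathcal D$ that depends on neither. The probability that step 1 succeeds and step 3 fails is therefore at most
\[
\eta+\E_{q\sim\mathcal D}\E_{A'}\psi(A',q)\le\eta+\eta'.
\]
Hence $P_\ell$ fails with probability at most $2\eta'+\eta$, and the lemma follows by induction.
\end{proof}

We now drop assumption~\eqref{eq:hyp}. Recall $E_d$ from~\eqref{eq:E}.

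\begin{theorem}\label{thm:fast}
Let $d\ge1$, $B\ge2$ and $0<\delta<1/2$. There is an algorithm using $O(d+\log^2(B/\delta))$ rows with the following guarantee. For every denoiser $D$ and all $x,\nu$ with $\norm x^2+\nu^2\le1$, with probability at least $1-\delta$,
\[
\norm{\hat x-x}^2+\nu^2\le16E_d+2^{-B}.
\]
It makes $\poly(B/\delta)$ calls to $D$ and runs in time $n\cdot\poly(dB/\delta)$.
\end{theorem}

\begin{proof}
Suppose first that~\eqref{eq:hyp} holds with a known $\sigma_*$ satisfying $d\sigma_*^2\ge2^{-B-3}$. Then $\mathrm{Redraw}(p,v,v/8)$ is an $8$-refiner with floor $v_*=4d\sigma_*^2$ and $O(d+\log(1/\eta))$ rows. Apply Lemma~\ref{lem:recycle} with $\beta=1$, $\ell=\lceil\log_2(B+3)\rceil$ and $\eta=\delta/2^{\ell+2}$. Since $G_\ell v_*\ge1$, the input $(0,G_\ell v_*)$ is legal. The output has squared error at most $v_*$ with probability $1-\delta/2$.

In general, do this on the same rows for each value $d\sigma_*^2=2^{i-B-3}\le2$, where $i=0,1,\dotsc$. Select among the outputs and the point $0$ by Fact~\ref{fact:select}, with $\eps=1$ and new rows. If $E_d\ge1$, the point $0$ is good enough. Otherwise the smallest value of $d\sigma_*^2$ exceeding $E_d$ satisfies~\eqref{eq:hyp}, and the selected point has squared error at most $8d\sigma_*^2\le\max(16E_d,2^{-B})$.
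\end{proof}

\section{Tight upper bound of $(1+\eps)d$ measurements}\label{sec:sharp}

With $\beta=\eps$, Lemma~\ref{lem:recycle} adds only about $\eps d$ rows to those of $P_0$. In Section~\ref{sec:base} we build an $(8/\eps)$-refiner with about $d$ rows. In Section~\ref{sec:overall} we deduce the main theorem and apply it to priors.

\subsection{A refiner with few rows}\label{sec:base}

\begin{lemma}\label{lem:base}
Assume~\eqref{eq:hyp}. Let $0<\eps\le1/10$, $0<\eta<1/2$, $d\ge\eps^{-3}$ and $k=\lceil(1+\eps)^4d\rceil$. There is an $(8/\eps)$-refiner with floor $(1+\eps)k\sigma_*^2$ and failure probability $\eta$. It uses $k+\poly(1/\eps)\log(k/\eta)$ rows and runs in time $n\cdot(k/\eta)^{\poly(1/\eps)}$.
\end{lemma}

\begin{proof}
Rescale so that the input is $(p_0,1)$. Set
\[
\gamma^2=\frac{\eps}{8(1+\eps)^2},\qquad J=\lceil\log_{1+\eps}(1/\gamma^2)\rceil\le\eps^{-2},\qquad u^2=C_1J\Big(J+\log\frac k{\gamma\eta}\Big),
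\]
where $C_1$ is a large constant. Let $M=\lceil e^{5u^2/\eps}\rceil=(k/\eta)^{\poly(1/\eps)}$. The condition on the floor says that $(1+\eps)\gamma^2/k\ge\sigma_*^2$. In this proof $A$ denotes the first $k$ rows.

\emph{The procedure.} We explore a tree of guesses. At stage $j=0,1,\dotsc,J$, a branch holds points $p_0,\dotsc,p_j$ and does the following.
\begin{enumerate}
\item Guess a point $\hat z_j$ in the affine hull of $p_0,\dotsc,p_j$. In orthonormal coordinates centered at $p_0$, its coordinates are multiples of $\gamma/k$ in $[-1,1]$. Add $\hat z_j$ to a list of candidates, and stop if $j=J$.
\item Let $q_j$ be the unit vector obtained by orthogonalizing the residual $A(x-p_j)$ against $q_0,\dotsc,q_{j-1}$. Let $h_j=A^Tq_j$.
\item Guess a multiple $\hat c_j$ of $1/k$ with $|\hat c_j|\le1/\gamma$. Set
\[
t_j=\sum_{i\le j}\hat c_i^2,\qquad \tau_j=\frac1{\sqrt{kt_j}},\qquad y_j=\hat z_j+\frac1{t_j\sqrt k}\sum_{i\le j}\hat c_ih_i.
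\]
\item Make $M$ trials at $y_j$ with parameters $\eps,\tau_j$, and guess one of them to be $p_{j+1}$.
\end{enumerate}
A branch that would divide by zero is abandoned. The tree has size $(k/\eta)^{\poly(1/\eps)}$. At the end we select a candidate by Fact~\ref{fact:select}, with new rows and failure probability $\eta/4$. It suffices to show that with probability $1-3\eta/4$ some candidate has squared error at most $(1+\eps)\gamma^2$.

\emph{The correct branch.} Let $z_j$ be the point of the affine hull nearest to $x$, and let $\rho_j=\norm{x-z_j}\le1$. Note that $\norm{z_j-p_0}\le1$. The correct branch rounds $z_j$ to $\hat z_j$, so that
\begin{equation}\label{eq:round}
\norm{\hat z_j-z_j}\le\gamma\sqrt J/k\le\gamma/\sqrt k.
\end{equation}
If $\rho_j\le\gamma$ then $\norm{x-\hat z_j}^2\le(1+1/k)\gamma^2$, and the branch ends in success. Otherwise it chooses $\hat c_j$ as described next, and takes $p_{j+1}$ to be the first trial with
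\begin{equation}\label{eq:progress}
\norm{x-p_{j+1}}^2\le\rho_j^2/(1+\eps).
\end{equation}
It ends in failure if there is no such trial. By the choice of $J$, it succeeds unless this happens.

Consider a stage with $\rho_j>\gamma$. By~\eqref{eq:progress}, each $p_i$ lies outside the affine hull of its predecessors. Also $x$ lies outside the hull of them all. So the vectors $e_i=x-p_i$, $i\le j$, are linearly independent. Let $V_j$ be their span and $\theta_0,\dotsc,\theta_j$ their Gram--Schmidt basis. The vector
\[
w_j=(x-z_j)/\rho_j^2
\]
is the unique element of $V_j$ with $\ip{w_j,e_i}=1$ for all $i\le j$. Its projection onto $V_i$ is therefore $w_i$. This gives $w_j=\sum_{i\le j}c_i\theta_i$, where $c_i=\ip{w_i,\theta_i}$ depends only on $x$ and $p_0,\dotsc,p_i$. The correct branch obtains $\hat c_j$ by rounding $c_j$ toward zero.

Put $\hat w_j=\sum_{i\le j}\hat c_i\theta_i$. Then $t_j=\norm{\hat w_j}^2\le1/\gamma^2$, $\norm{w_j}=1/\rho_j\ge1$, and $\norm{\hat w_j-w_j}\le\sqrt J/k\le\eps^2$. Hence
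\begin{equation}\label{eq:tau}
\gamma^2/k\le\tau_j^2\le(1+\eps)\rho_j^2/k.
\end{equation}

\emph{The law of $h_j$.} Condition on the past of the correct branch. This consists of $A\theta_i$ and $A^Tq_i$ for $i<j$, together with all coins used so far, and it determines $p_j$, $\theta_j$ and $\hat c_j$. Each revealed product is with a vector determined by what was revealed before it. So by rotation invariance, the block of $A$ between $V_{j-1}^\perp$ and $\{q_0,\dotsc,q_{j-1}\}^\perp$ is still a standard Gaussian matrix.

The vectors $q_0,\dotsc,q_{j-1}$ span $AV_{j-1}$. Thus $h_j\perp V_{j-1}$, and the part of $A\theta_j$ orthogonal to these vectors is $\chi_jq_j$, where $\chi_j$ is a chi variable with $k-j$ degrees of freedom. This gives $\ip{h_j,\theta_j}=\chi_j$. Given $A\theta_j$ as well, the part of $h_j$ in $V_j^\perp$ is standard Gaussian. Complete it with an independent standard Gaussian $g_j'$ on $V_j$, which we count among the coins. We obtain
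\begin{equation}\label{eq:h}
h_j=\sqrt k\,\theta_j+g_j+\Delta_j,\qquad \Delta_j=(\chi_j-\sqrt k)\theta_j-g_j',
\end{equation}
where $g_j\sim N(0,I)$ given the past. With probability $1-\eta/4$, all stages have $\norm{\Delta_j}^2=O(J+\log(1/\eta))$.

\emph{The law of $y_j$.} The value $t_j$ is random, but it is one of the at most $k^2/\gamma^2$ multiples of $1/k^2$ in $(0,1/\gamma^2]$. For each fixed such $t$, define
\[
W_t=\sum_{i:\,t_i\le t}\hat c_ig_i+\Big(t-\sum_{i:\,t_i\le t}\hat c_i^2\Big)^{1/2}Z,
\]
where $i$ ranges over the stages at which the correct branch reaches step 2. Each coefficient is determined before its Gaussian vector is drawn, and the squares of the coefficients sum to $t$. Successive conditioning gives $\E\exp(\ip{a,W_t}-t\norm a^2/2)=1$ for every $a$, so $W_t\sim N(0,tI)$. Therefore
\[
Y_t=x+\frac{W_t}{t\sqrt k}\sim N\Big(x,\frac I{kt}\Big).
\]
Since $(1+\eps)/(kt)\ge\sigma_*^2$, Lemma~\ref{lem:robust} applies. By a union bound, its conclusion holds for every $Y_t$ with probability $1-\eta/4$.

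Using~\eqref{eq:h} and $x-z_j=w_j/\norm{w_j}^2$, we have
\[
y_j-Y_{t_j}=(\hat z_j-z_j)+\Big(\frac{\hat w_j}{\norm{\hat w_j}^2}-\frac{w_j}{\norm{w_j}^2}\Big)+\frac1{t_j\sqrt k}\sum_{i\le j}\hat c_i\Delta_i.
\]
The first term has norm at most $\tau_j$, by~\eqref{eq:round} and~\eqref{eq:tau}. The second has norm
\[
\frac{\norm{\hat w_j-w_j}}{\norm{\hat w_j}\,\norm{w_j}}\le\tau_j\sqrt{J/k}\le\tau_j.
\]
The third has norm at most $\tau_j\sqrt J\max_i\norm{\Delta_i}$, by Cauchy--Schwarz. So on the two events above, $\norm{y_j-Y_{t_j}}\le u\tau_j$. By Lemma~\ref{lem:robust} and~\eqref{eq:tau}, $y_j$ is then a point at which a trial has squared error at most
\[
(1+\eps)^2d\tau_j^2\le(1+\eps)^3d\rho_j^2/k\le\rho_j^2/(1+\eps)
\]
with probability at least $\alpha=(\eps/4)^2e^{-4u^2/\eps}$. The trials use fresh coins. So the probability that at some stage $y_j$ is such a point, and yet all $M$ trials violate~\eqref{eq:progress}, is at most $Je^{-\alpha M}\le\eta/4$.
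\end{proof}

\subsection{The overall upper bound}\label{sec:overall}

\begin{theorem}\label{thm:main}
Let $d\ge1$, $B\ge2$ and $0<\eps,\delta<1/2$. There is an algorithm using
\[
m=(1+\eps)d+\poly(1/\eps)\log^2(B/\delta)
\]
rows with the following guarantee. For every denoiser $D$ and all $x,\nu$ with $\norm x^2+\nu^2\le1$, with probability at least $1-\delta$,
\[
\norm{\hat x-x}^2+\nu^2\le(1+\eps)E_d+2^{-B}.
\]
It runs in time $n\cdot(dB/\delta)^{\poly(1/\eps)}$.
\end{theorem}

\begin{proof}
It suffices to take $\eps\le1/10$ and to prove the bounds with $1+O(\eps)$ in place of $1+\eps$. We may assume $d\ge\eps^{-3}$. Indeed, for $c\ge1$, replacing $d$ by $cd$ and $D(y,\sigma)$ by $D(y+\sqrt{c-1}\,\sigma Z,\sqrt c\,\sigma)$ leaves the quantity~\eqref{eq:E} unchanged.

Follow the proof of Theorem~\ref{thm:fast} with the same $\ell$ and $\eta$, but with $\beta=\eps$ and the refiner of Lemma~\ref{lem:base}. Its floor $v_*=(1+O(\eps))d\sigma_*^2$ is at least $d\sigma_*^2$. So Lemma~\ref{lem:recycle} applies, and $G_\ell v_*\ge1$. Try the values $d\sigma_*^2=(1+\eps)^i2^{-B-3}\le2$, and make the final selection with accuracy $1+\eps$. The squared error is at most $(1+O(\eps))E_d+2^{-B}$. The number of rows is
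\[
(1+O(\eps))d+\poly(1/\eps)\big(\log d+\log^2(B/\delta)\big),
\]
and $\poly(1/\eps)\log d\le\eps d+\poly(1/\eps)$.
\end{proof}

For a prior $\mu$ with bounded support, let $D_\mu(y,\sigma)=\E[U\mid U+\sigma Z=y]$, where $U\sim\mu$. This is the function that a diffusion model learns.

\begin{corollary}\label{cor:prior}
Suppose $\norm x^2+\nu^2\le1$, the ball of radius $r$ around $x$ has $\mu$-mass at least $e^{-H}$, and $d>2H$. Given $D_\mu$, and with the rows, time and success probability of Theorem~\ref{thm:main}, one can achieve
\[
\norm{\hat x-x}^2+\nu^2\le(1+\eps)\frac{r^2+\nu^2}{1-2H/d}+2^{-B}.
\]
\end{corollary}

\begin{proof}
The mismatched estimation identity~\cite{Ver10}, a consequence of Girsanov's theorem, states that
\begin{equation}\label{eq:kl}
\int_0^t\E\norm{D_\mu(x+Z/\sqrt s,1/\sqrt s)-x}^2\,ds=2\,\mathrm{KL}\big(N(x,I/t)\,\big\|\,\mu*N(0,I/t)\big).
\end{equation}
Let $\mu'$ be $\mu$ conditioned on the ball. Since $\mu\ge e^{-H}\mu'$ and relative entropy is convex, the right side is at most $2H+tr^2$.

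We average over noise levels, in the manner of~\cite{YB99}. On input $(y,\sigma)$, draw $s$ uniformly from $(0,1/\sigma^2)$ and return $D_\mu(y+\sqrt{1/s-\sigma^2}\,Z,\,1/\sqrt s)$. By~\eqref{eq:kl}, this denoiser has $\mse(\sigma)\le2H\sigma^2+r^2$. Hence $E_d\le(r^2+\nu^2)/(1-2H/d)$.
\end{proof}

\begin{corollary}\label{cor:learned}
Let $\mu$ be supported in the ball of radius $1/2$, and let $\nu\le1/2$. Suppose $e^H$ balls of radius $r$ cover all but $\delta$ of its mass. Let $d=16(H+\log(1/\delta))$, and let $D$ be any denoiser with
\[
\E_{x\sim\mu}\int_0^{d/r^2}\E\norm{(D-D_\mu)(x+Z/\sqrt s,1/\sqrt s)}^2\,ds\le\delta d/8 .
\]
Given $D$ and $O(H+\log^2(B/\delta))$ rows, one can recover $x\sim\mu$ with squared error $O(r^2+\nu^2)+2^{-B}$, with probability $1-4\delta$, in the time of Theorem~\ref{thm:fast}.
\end{corollary}

\begin{proof}
With probability $1-2\delta$, the signal lies in one of the given balls that has mass at least $\delta e^{-H}$. The ball of radius $2r$ around $x$ then has mass at least $e^{-d/16}$. With probability $1-\delta$, the integral in the statement is at most $d/8$ at $x$. Average $D$ over noise levels as in the previous proof. On these events, for $\sigma^2\ge r^2/d$, the averaged denoiser has
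\[
\mse(\sigma)\le2(d\sigma^2/8+4r^2)+2d\sigma^2/8=d\sigma^2/2+8r^2.
\]
So $E_d\le16r^2+2\nu^2$, and we apply Theorem~\ref{thm:fast}.
\end{proof}

\section{Lower bounds for adaptive schemes}

A scheme may now choose arbitrary measurement vectors as functions of earlier answers, and the answers are exact. We first treat schemes that see the prior only through its denoiser, and then schemes designed for a given model.

\subsection{The constant $2$ for black-box schemes}

We model finite precision by adding exponentially small noise to the output of the denoiser.

\begin{theorem}\label{thm:blackbox}
Fix $0<\eps<1$. Let $n\to\infty$, and let $H=\log N$ satisfy $H=\omega(\log n)$ and $H=o(n)$. Consider a scheme that makes at most $(2-\eps)H$ adaptive measurements of $x\sim\mu$, and that accesses $\mu$ only by $e^{o(H)}$ calls to $D_\mu+N^{-\eps/20}Z$. For some $\mu$ that is uniform on $N$ unit vectors, it achieves $\norm{\hat x-x}\le1/2$ with probability $o(1)$.
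\end{theorem}

The added noise increases $\mse$ by only $nN^{-\eps/10}=o(1)$. So the proof of Corollary~\ref{cor:prior} gives error $o(1)$ in this setting from $(2+\eps)H$ nonadaptive measurements and $\poly(H)$ calls.

\begin{proof}
Choose the $N$ points independently and uniformly on the sphere. By symmetry we may take $x$ to be the first. Let $\mu'$ be uniform on the others, and run the scheme with $D_{\mu'}$ in place of $D_\mu$. This oracle is independent of $x$.

Orthonormalize the $m$ measurement vectors. By rotation invariance the answers are distributed as $m$ coordinates of a uniform unit vector. Moreover, at every moment the unmeasured part of $x$ has a uniformly random direction in the unmeasured subspace. So with probability $1-o(1)$ the measured part has squared norm at most $(2-\eps+o(1))H/n$, and the unmeasured part has inner product $o(\sqrt{H/n})$ with the direction of each query and of the output. Each of these vectors $y$ then satisfies
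\[
\ip{y,x}\le a\norm y,\qquad\text{where }a^2=(2-\eps/2)H/n.
\]
In particular $\norm{\hat x-x}^2\ge1-a^2$, and this run fails.

For a unit vector $\theta$, the cap $\{z:\ip{\theta,z}\ge a\}$ has measure $N^{-1+\eps/4-o(1)}$. Split the points of $\mu'$ into $\lfloor N^{\eps/8}\rfloor$ nearly equal groups. Caps have VC dimension at most $n+1=N^{o(1)}$. By the $\varepsilon$-net theorem~\cite{HW87}, a given group misses some such cap with probability $\exp(-N^{\eps/8-o(1)})$. So with probability $1-o(1)$, every group meets every such cap.

The posterior weight of a unit vector increases with its inner product with the query. Thus at each query of the run, the posterior under $\mu$ gives $x$ weight $O(N^{-\eps/8})$, and $\norm{D_\mu-D_{\mu'}}=O(N^{-\eps/8})$. The noisy answers of the two oracles are then $O(N^{\eps/20-\eps/8})$-close. Summing over the queries, the two runs can be coupled to agree with probability $1-o(1)$. Averaging over $\mu$ completes the proof.
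\end{proof}

\subsection{A lower bound for every model}

Let $T\subseteq\R^n$ have at least two points. Define $d(T)$ as the supremum of $\log|P|$ over sets $P\subseteq T$ whose pairwise distances lie in $[r,8r]$ for some $r>0$. Up to a constant factor this is the doubling dimension of $T$. For $k$-sparse vectors it is $\Theta(k\log(en/k))$.

By Appendix~\ref{app:net}, some denoiser has $\mse(\sigma)=O(d(T)\sigma^2+\dist(x,T)^2)$ at every $x$. For $\nu=0$ and a suitable $d=O(d(T))$, this gives $E_d=O(\dist(x,T)^2)$. So for $\norm x\le1$, Theorem~\ref{thm:fast} achieves~\eqref{eq:l2l2} up to an additive $2^{-B/2}$ with $O(d(T)+\log^2B)$ nonadaptive measurements.

The lower bound follows the plan of~\cite{PW13}: a measurement taken when $b$ bits are known reveals $O(b+1)$ more. To handle an arbitrary model, we give the noise the same covariance as the signal.

\begin{theorem}\label{thm:models}
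Suppose a scheme achieves~\eqref{eq:l2l2} for $T$ with constant $C$, using $m_i$ measurements in round $i$ of $R$ rounds and $m$ in total. Then
\[
d(T)=O\Big(\prod_{i=1}^R(1+m_i)\Big)=O\big((1+m/R)^R\big).
\]
In particular $m=\Omega(d(T))$ for nonadaptive schemes, and $m\ge\log d(T)-O(1)$ for all schemes.
\end{theorem}

\begin{proof}
Let $X$ be uniform on a set $P$ as in the definition of $d(T)$. Translate so that $\E X=0$. The covariance $\Sigma$ of $X$ has trace at most $32r^2$. Give the scheme the input $X+W$, where $W\sim N(0,\Sigma/K)$ and $K=O((C+1)^2)$ is large enough that $(C+1)\norm W<r/2$ with probability $0.9$. The point of $P$ nearest to $\hat x$ is then $X$ with probability at least $0.6$. Fix the coins so that this remains true. Let $I_i$ be the mutual information between $X$ and the answers in the first $i$ rounds. By Fano's inequality, $I_R\ge0.6\log|P|-\log2$.

On the range of $\Sigma$, choose coordinates in which $W\sim N(0,I)$ and $\E XX^T=KI$. Orthonormalize the measurements in these coordinates and discard redundant ones. A measurement $a$ in round $i$ returns $Y=\ip{a,X}+g$. The variables $g$ of one round are independent standard Gaussians, given $X$ and the earlier answers $\mathcal F$.

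Differential entropy is at most the cross entropy with the Cauchy density. Hence
\[
h(Y\mid\mathcal F)\le\log\pi+\E\log(1+Y^2)\le\log\pi+\E\log(2+\ip{a,X}^2).
\]
If $X$ were independent of $\mathcal F$, the mean of $2+\ip{a,X}^2$ would be $2+K$. By the Donsker--Varadhan inequality, the last expectation is therefore at most $I_{i-1}+\kappa$, where $\kappa=\log(2+K)$. Also $h(g)=\frac12\log(2\pi e)>\log\pi$. Subadditivity of entropy now gives $I_i-I_{i-1}\le m_i(I_{i-1}+\kappa)$. Thus $I_R+\kappa\le\kappa\prod_i(1+m_i)$, and the product is at most $(1+m/R)^R\le e^m$.
\end{proof}

\appendix

\section{Measurement Noise as an Extra Coordinate}\label{app:noise}

The noisy observations $Ax+\nu\xi$ are noiseless observations of $\bar x=(x,\nu)\in\R^{n+1}$ by the Gaussian matrix $[A\ \ \xi]$. Extend $D$ to $\R^{n+1}$ by ignoring the last coordinate of its input and putting zero in the last coordinate of its output. Its mean squared error at $\bar x$ is $\mse(\sigma)+\nu^2$, and the squared distance from $(\hat x,0)$ to $\bar x$ is $\norm{\hat x-x}^2+\nu^2$. So the noiseless theorems in $\R^{n+1}$ give the stated guarantees, provided the algorithms can be run without knowing the column $\xi$.

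They can. Every point at which a residual is computed is an affine combination of $0$ and outputs of $D$. Its last coordinate is zero, so the residual does not require $\xi$. The only other use of the measurement vectors is to form inputs to $D$, and there the last coordinate is ignored. The value of $\nu$ is never needed either.

\section{A Denoiser for Every Model}\label{app:net}

The following argument is standard; see, e.g.,~\cite{Bir83}.

\begin{lemma}
For every $T$ there is a denoiser with $\mse(\sigma)=O(d(T)\sigma^2+\dist(x,T)^2)$ for all $x$ and $\sigma$.
\end{lemma}

\begin{proof}
Let $d=d(T)\ge\log2$ and $r=\sigma\sqrt d$. Let $P$ be a maximal $r$-separated subset of $T$, and let $D(y,\sigma)$ be the point of $P$ nearest to $y$. By the definition of $d$, the part of $T$ in any ball is covered by $e^d$ balls of one quarter the radius. So for $j\ge1$, any ball of radius $2^jr$ contains $e^{O(jd)}$ points of $P$.

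Let $p_0\in P$ be nearest to $x$, and let $a=\norm{x-p_0}\le\dist(x,T)+r$. Suppose $p\in P$ has $s=\norm{p-p_0}\ge4a$. It can be chosen only if $\ip{\sigma Z,p-p_0}\ge s^2/2-as\ge s^2/4$, which has probability at most $e^{-s^2/(32\sigma^2)}$. Summing over the shells $2^{j-1}r\le s<2^jr$,
\[
\E\norm{D(x+\sigma Z,\sigma)-p_0}^2\le16a^2+\sum_{j\ge1}4^jr^2\min\big(1,\,e^{O(jd)-4^jd/128}\big)=O(a^2+r^2).
\]
The lemma follows from the triangle inequality.
\end{proof}

\end{document}
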